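\documentclass[letterpaper,reqno,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\operatorname{loc}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\title{A sharp $k$-linear Kakeya estimate over quadratic extension fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study sets $\LL$ of lines in $\FF_q^n$, $q=p^2$, that obey the polynomial Wolff axioms. If the lines through each point robustly span $k$ dimensions, we show that they cover $\gtrsim q^{(k+1)/2-\eps}|\LL|^{1/2}$ points. For $k=2$ this is Wolff's hairbrush bound, and products of Heisenberg groups show that it is sharp for every $k$. When the lines through a point span few dimensions, we control their number using a Levi form. It follows that $q^{n-1}$ lines obeying the axioms cover $\gtrsim q^{(2n+2)/3-\eps}$ points, and we find the optimal exponent for $n=4,5,6,7$ and $9$.
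\end{abstract}

\section{Introduction}
Most geometric arguments in the Kakeya problem do not use the full strength of the hypothesis that the lines point in different directions. They use only that few lines lie in a common plane or, more generally, in a common variety of low degree. Guth and Zahl \cite{GZ} formalized the latter condition. Its finite field form is as follows.

\begin{defn}
A set $\LL$ of lines in $\FF_q^n$ obeys the polynomial Wolff axioms with constants $(C_D)_{D\geq1}$ if every variety of dimension $m\geq 1$ that is cut out by polynomials of degree at most $D$ contains at most $C_Dq^{m-1}$ lines of $\LL$.
\end{defn}

By Dvir's theorem \cite{D}, $q^{n-1}$ lines with distinct directions cover $\gtrsim q^n$ points. The axioms alone do not imply this when $q=p^2$. Indeed, the Heisenberg group of Katz, \L aba and Tao \cite{KLT}, in the finite form given by Mockenhaupt and Tao \cite{MT}, is a set of $q^{5/2}$ points in $\FF_q^3$ containing $q^2$ lines that obey the axioms. It shows that Wolff's hairbrush argument \cite{W} is sharp in three dimensions. Katz and Zahl \cite[Appendix A]{KZ} asked whether subfields give rise to stronger examples in four dimensions. In any dimension one can take products of Heisenberg groups, and we expect that over $\FF_{p^2}$ nothing is smaller.

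\begin{conj}\label{mainConj}
Let $q=p^2$ with $p$ prime. Then $q^{n-1}$ lines in $\FF_q^n$ that obey the polynomial Wolff axioms cover $\gtrsim_\eps q^{\,n-\frac12\lfloor\frac{n-1}{2}\rfloor-\eps}$ points.
\end{conj}

We prove a sharp $k$-linear estimate in this setting, and we prove the conjecture in several dimensions. A \emph{shading} of $\LL$ is a choice of sets $Y(\ell)\subset\ell$ with $|Y(\ell)|\geq q/2$. Write
\[
E=\bigcup_{\ell\in\LL}Y(\ell),\qquad \LL(x)=\{\ell\in\LL\colon x\in Y(\ell)\}.
\]
We call $(\LL,Y)$ \emph{$(k,\eta)$-transverse} if for each $x\in E$, every $(k-1)$-plane through $x$ contains at most $q^{-\eta}|\LL(x)|$ lines of $\LL(x)$.

\begin{thm}\label{kLinearThm}
Let $2\leq k\leq n$ and $\eps,\eta>0$, and let $q=p^2$ with $p$ prime. Let $\LL$ be a set of lines in $\FF_q^n$ that obeys the polynomial Wolff axioms, and let $Y$ be a shading for which $(\LL,Y)$ is $(k,\eta)$-transverse. Then
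\begin{equation}\label{kLinearBd}
|E|\geq c\,q^{\frac{k+1}{2}-\eps}\,|\LL|^{1/2},
\end{equation}
where $c>0$ depends only on $n,\eps,\eta$ and $(C_D)$.
\end{thm}

For every $k$ there is an example in $\FF_q^{2k-1}$ with $|E|=q^{(k+1)/2}|\LL|^{1/2}$. Without a transversality hypothesis we have the following.

\begin{thm}\label{linearThm}
Let $n\geq4$ and $\eps>0$, and let $q=p^2$ with $p$ prime. Let $\LL$ be a set of $q^{n-1}$ lines in $\FF_q^n$ that obeys the polynomial Wolff axioms, and let $Y$ be a shading. Then
\begin{equation}\label{linearBd}
|E|\geq c\,q^{d-\eps},\qquad d=n-\frac12\Big\lfloor\frac{2n-4}{3}\Big\rfloor\geq\frac{2n+2}{3},
\end{equation}
where $c>0$ depends only on $n,\eps$ and $(C_D)$. For $n=4,5,6,7,9$ we have $d=\frac72,4,5,\frac{11}2,7$ respectively. In these dimensions $d$ is optimal, and Conjecture \ref{mainConj} is true.
\end{thm}

The hairbrush argument works inside planes. Our argument works instead with the tangent spaces of $E$. Regard $\FF_q^n$ as $\FF_p^{2n}$, and think of $\FF_p$ as the real numbers and of $\FF_q$ as the complex numbers. Following long chains of lines, we first reduce to the case where $E$ is dense in a real variety $X$ of bounded degree. Let $r$ be the complex dimension of the largest complex subspace $\DD$ of a tangent space of $X$. Every line is tangent to $\DD$, so transversality gives $r\geq k$. The complex Zariski closure of $X$ has dimension $\dim X-r$, and applying the axioms to it gives \eqref{kLinearBd}.

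If $r$ is small, then the lines through a point can be numerous only if they nearly fill $\DD$. But their directions are null vectors for the Levi form of $X$. This forces the Levi form to have at most one independent component, and the Jacobi identity then shows that $X$ has real codimension at most one in its complex closure. This is how we obtain \eqref{linearBd}. The division into a transverse case and a plany case follows \cite{KZ}.

The hairbrush argument gives the exponent $\frac{n+2}2$ in \eqref{linearBd} over every finite field \cite{MT}. For $n=4$, Tao \cite{T} showed that the exponent $3$ cannot be improved if only linear varieties are excluded, and he gained $1/16$ by using reguli. \L aba, Rai Choudhuri and Zahl \cite{LRZ} adapted the planebrush of \cite{KZ} to obtain the exponent $10/3$ for plany sets of lines in $\FF_q^4$. Over prime fields, Ellenberg and Hablicsek \cite{EH} showed that there is no analogue of the Heisenberg group in three dimensions.

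Several of our tools are borrowed. We use the pseudofinite dimension of Hrushovski \cite{Hr}, in the form used by Bays and Breuillard \cite{BB}. Lemma \ref{smoothZero} uses a Frobenius argument of Hochster and Huneke \cite{HH}. The transport of vanishing orders in Lemma \ref{chainDim} comes from the theory of Fano varieties \cite{Ca,KMM}, and the study of lines through the brackets of a distribution containing them goes back to Hwang and Mok \cite{HM}.

Our results are partial. We do not prove Conjecture \ref{mainConj} for $n=8$ or $n\geq10$, and we do not treat the cubic extensions suggested in \cite{KZ}. We also obtain no new Euclidean estimate. The Euclidean Kakeya conjecture was proved for $n=3$ by Wang and Zahl \cite{WZ}, and it follows for all $n$ from the local smoothing theorem recently announced by OpenAI; see \cite{Wa}. We do not use these results.

\section{Technical preliminaries and tools}

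\subsection{Passing to a limit}
If Theorem \ref{kLinearThm} or \ref{linearThm} is false, then for some fixed choice of the parameters there are triples $(p_i,\LL_i,Y_i)$ that violate it with $c=1/i$. Necessarily $p_i\to\infty$. Take an ultrapower of the hereditarily finite sets along a nonprincipal ultrafilter on $\mathbb N$. Its elements are called \emph{internal}. Our sequences define internal objects $p,\LL,Y,E$ and fields $F=\FF_p\subset K=\FF_{p^2}$. As abstract fields these have characteristic zero. Write $K=F(J)$ with $J^2\in F$, and identify $K^n$ with $F^{2n}$. An internal polynomial may have nonstandard degree, but a \emph{variety} is always an ordinary one, cut out by finitely many polynomials of finite degree.

For a nonempty internal set $S$, we write $\log_p|S|$ for the standard part of this quantity. A \emph{base} is a countable set $A$ of internal objects that includes $p,F,K,J,\LL$ and $Y$. Define
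\[
H(a|A)=\inf\{\log_p|S|\colon a\in S,\ S\text{ is an internal set definable over }A\}.
\]
This depends only on the type of $a$ over $A$, and it behaves like conditional entropy. It does not increase when $A$ is enlarged, and it has the following properties \cite[\S2]{Hr}, \cite[\S2]{BB}. (The continuity hypothesis in these references holds because cardinality is definable.)
\begin{itemize}
\item[(H1)] $H(a,b|A)=H(a|A,b)+H(b|A)$.
\item[(H2)] Each nonempty internal set $S$ that is definable over $A$ has an element $a$ with $H(a|A)=\log_p|S|$.
\item[(H3)] If $B\supset A$ is a base, then there is $a'$ with the same type over $A$ as $a$, and with $H(a'|B)=H(a|A)$.
\end{itemize}

We call $b$ \emph{null} over $A$ if $H(b|A)=0$. By (H1), adding finitely many null elements to $A$ does not change $H(\cdot|A)$, and anything definable from finitely many null elements is null. The null elements of $F$ form a subfield $F_A$ that is algebraically closed in $F$. For $a\in F^N$, let $\loc(a|A)$ be the smallest variety defined over $F_A$ that contains $a$. It is geometrically irreducible, and $a$ is a generic point of it. Since a variety of dimension $m$ has $O(p^m)$ points,
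\begin{equation}\label{HleqDim}
H(a|A)\leq\dim\loc(a|A).
\end{equation}

Let $\PP_A$ be the ring of internal polynomials on $F^N$ that are null over $A$ and have degree at most $p^{1-\eps}$ for some real $\eps>0$. It contains the ordinary polynomials over $F_A$, and it is closed under differentiation.

\begin{lem}\label{SZ}
Let $\Pi\subset F^N$ be an affine subspace and let $x\in\Pi$ satisfy $H(x|A,\Pi)=\dim\Pi$. If $P\in\PP_A$ and $P(x)=0$, then $P$ vanishes identically on $\Pi$.
\end{lem}
\begin{proof}
Otherwise $P$ has at most $p^{\dim\Pi-\eps}$ zeros on $\Pi$, by the Schwartz--Zippel lemma. Then $H(x|A,\Pi)=H(x|A,\Pi,P)<\dim\Pi$.
\end{proof}

\subsection{Flags}
\begin{defn}
A flag over $A$ is a pair $(x,\ell)$ with $\ell\in\LL$, $x\in Y(\ell)$ and $H(x|A,\ell)=2$. Its size is $h=H(x|A)$, and its multiplicity is $\kappa=H(\ell|A,x)$.
\end{defn}
By (H1), every flag satisfies
\begin{equation}\label{doubleCount}
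H(\ell|A)=h+\kappa-2.
\end{equation}

\begin{lem}\label{firstFlag}
Over any base $A_0$ there is a flag $(x,\ell)$ whose size $h_0$ and multiplicity $\kappa_0$ satisfy
\[
h_0\leq\log_p|E|,\qquad\kappa_0=\log_p|\LL(x)|,\qquad h_0+\kappa_0=\log_p|\LL|+2.
\]
\end{lem}
\begin{proof}
Apply (H2) to the set of pairs with $x\in Y(\ell)$. We obtain a pair with $H(x,\ell|A_0)=\log_p|\LL|+2$, and this is the largest possible value. Since $H(\ell|A_0)\leq\log_p|\LL|$, the pair is a flag. Clearly $h_0\leq\log_p|E|$ and $\kappa_0\leq\log_p|\LL(x)|$. If the last inequality were strict, then (H2) would give $\ell'\in\LL(x)$ with $H(x,\ell'|A_0)>H(x,\ell|A_0)$.
\end{proof}

\subsection{Polynomials with nonvanishing gradient}
Counting parameters produces a polynomial that vanishes on a given set. We will also need its gradient to be nonzero. In the next lemma $p$ is an ordinary prime.

\begin{lem}\label{smoothZero}
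Let $p>4m$, and suppose that a nonzero polynomial $P$ of degree $D<p$ vanishes on $S\subset\FF_p^m$. Then there are $O_m(\log p)$ polynomials of degree at most $D$ so that at each point of $S$, one of them vanishes and has nonzero gradient.
\end{lem}
\begin{proof}
Let $S'\subset S$ be the set where $P$ vanishes to order at least $4m$. The points of $S\setminus S'$ are handled by the partial derivatives of $P$ of order less than $4m$. By iteration, it suffices to find a nonzero polynomial of degree at most $D/2$ that vanishes on $S'$.

Let $M=\lceil p/4\rceil$, and write
\[
P^M=\sum_{\alpha\in\{0,\dots,p-1\}^m}x^\alpha\,Q_\alpha(x_1^p,\dots,x_m^p).
\]
Some $Q_\alpha$ is nonzero, and each has degree at most $MD/p\leq D/2$. If $a\in S'$, then $P^M$ vanishes to order at least $mp$ at $a$. Hence it lies in the ideal generated by the polynomials $(x_i-a_i)^p=x_i^p-a_i$. Modulo this ideal, $P^M$ equals $\sum x^\alpha Q_\alpha(a)$, and the monomials $x^\alpha$ are linearly independent. Thus $Q_\alpha(a)=0$ for every $\alpha$.
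\end{proof}

\section{Chains of lines}
In this section we replace a flag by one whose point is dense in a variety that is connected by lines. A \emph{distribution} on $X=\loc(x|A)$ is a linear subspace, over the function field $F_A(X)$, of the rational vector fields on $X$. It is \emph{integrable} if it is closed under brackets. Since $x$ is generic, a distribution has a fiber at $x$ whose dimension equals its rank. We say that it is \emph{tangent} to $(x,\ell)$ if this fiber contains the two-dimensional $F$-space parallel to $\ell$.

\begin{defn}
A flag $(x,\ell)$ over $A$ is reduced if $X=\loc(x|A)$ has the following properties.
\begin{itemize}
\item[(i)] $\dim X=H(x|A)$.
\item[(ii)] The only integrable distribution on $X$ that is tangent to $(x,\ell)$ is $TX$.
\end{itemize}
\end{defn}

\begin{prop}\label{reduction}
Let $(x,\ell)$ be a flag over $A$ with size $h$ and multiplicity $\kappa$, and let $\theta>0$. Then over some base $B\supset A$ there is a reduced flag that has the same type over $A$ as $(x,\ell)$, size at most $h$, and multiplicity at least $\kappa-\theta$.
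\end{prop}

\subsection{The formal germ at a point}
Let $x\in F^N$, and define $I=\{P\in\PP_A\colon P(x)=0\}$. Choose $P_1,\dots,P_m\in I$ whose differentials at $x$ form a basis for the span of $\{dP(x)\colon P\in I\}$. The derivatives of finite order of an internal polynomial define an ordinary formal Taylor series at $x$. The series of $P_1,\dots,P_m$ cut out a smooth formal germ $Z_x$ of dimension $f=N-m$.

\begin{lem}\label{germ}
Every element of $I$ vanishes on $Z_x$, and $f\leq H(x|A)$.
\end{lem}
\begin{proof}
We may suppose that the Jacobian determinant of $P_1,\dots,P_m$ in the first $m$ variables is nonzero at $x$. For $j>m$, let $D_jQ$ be the Jacobian determinant of $P_1,\dots,P_m,Q$ in the variables numbered $1,\dots,m,j$. The derivations $D_j$ preserve $\PP_A$, they annihilate $P_1,\dots,P_m$, and they span the tangent space of $Z_x$. If $Q\in I$, then $D_jQ(x)=0$ by the choice of $P_1,\dots,P_m$, so $D_jQ\in I$. Hence all derivatives of $Q$ along $Z_x$ vanish at $x$. Since $F$ has characteristic zero, $Q$ vanishes on $Z_x$.

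Let $x'\in F^f$ consist of the last $f$ coordinates of $x$. If $H(x|A)<f$, then $x'$ lies in a set $S\subset F^f$ that is definable over $A$ and has at most $p^{f-\eps}$ elements. Some nonzero polynomial of degree at most $fp^{1-\eps/f}$ vanishes on $S$. Apply Lemma \ref{smoothZero}, and take the first suitable family of polynomials in a definable ordering of the hereditarily finite sets. This family is definable over $A$ and has $O(\log p)$ members, so each member is null over $A$. We obtain $P\in I$ that depends only on the last $f$ variables and has $dP(x)\neq0$. But then $dP(x)$ is independent of $dP_1(x),\dots,dP_m(x)$, which is a contradiction.
\end{proof}

\subsection{The endpoint of a chain}
Fix a flag $(x,\ell)$ over $A$ with size $h$ and multiplicity $\kappa$. Using (H3), choose $x_0=x,\ell_1,x_1,\ell_2,x_2,\dots$ in this order, so that $(x_{i-1},\ell_i)$ and $(x_i,\ell_i)$ have the same type over $A$ as $(x,\ell)$, and
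\[
H(\ell_i|A,x_0,\ell_1,\dots,x_{i-1})=\kappa,\qquad H(x_i|A,x_0,\ell_1,\dots,x_{i-1},\ell_i)=2.
\]
Let $B=A\cup\{x_0\}$. Each $(x_i,\ell_i)$ is a flag over $B$, and its size $h_i=H(x_i|B)$ is at most $h$.

\begin{lem}\label{chainMult}
For each $\theta>0$, one of the flags $(x_i,\ell_i)$ has multiplicity at least $\kappa-\theta$ over $B$.
\end{lem}
\begin{proof}
By (H1), $H(\ell_i|B)\geq H(x_{i-1},\ell_i|B)-2=h_{i-1}+\kappa-2$ for $i\geq 2$. By \eqref{doubleCount}, the multiplicity of $(x_i,\ell_i)$ is therefore at least $\kappa-(h_i-h_{i-1})$. The numbers $h_i$ lie in $[0,2n]$, so their increments cannot all exceed $\theta$.
\end{proof}

\begin{lem}\label{chainDim}
For every $i$, we have $\dim\loc(x_i|B)\leq h$.
\end{lem}
\begin{proof}
By Lemma \ref{SZ}, an element of $\PP_A$ that vanishes at $x_{i-1}$ or at $x_i$ vanishes identically on $\ell_i$. Thus the ideal $I$ is the same at all points of the chain. Applying this remark to Jacobian minors, we see that the same polynomials $P_1,\dots,P_m$ define all the germs $Z_{x_i}$. Their common dimension $f$ is at most $h$, by Lemma \ref{germ}. We will prove the following.

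\medskip\noindent
{\bf Claim.} \emph{If an ordinary polynomial $Q$ of degree at most $M$ vanishes to order $w$ on $Z_{x_{i-1}}$, then it vanishes to order $w-M$ on $Z_{x_i}$.}
\medskip

The claim implies the lemma. Indeed, $Z_{x_0}$ is defined over $F_B$. Among the polynomials over $F_B$ of degree at most $M$, those that vanish to order $iM+1$ on $Z_{x_0}$ have codimension at most $(iM+1)^f$, and by the claim they vanish at $x_i$. Hence the Hilbert function of $\loc(x_i|B)$ is $O(M^f)$.

To prove the claim, write $y=x_i$ and $v=x_{i-1}-x_i$, and let $\lambda=\{y+\tau v\colon\tau\in F\}$. We have $H(x_{i-1},x_i|A,\ell_i)=4$, and $\ell_i$ contains $O(p^2)$ lines over $F$. It follows that $v\neq0$ and $H(x_{i-1},x_i|A,\lambda)=2$, so
\begin{equation}\label{genericOnLambda}
H(y|A,\lambda)=1.
\end{equation}
Let $y(s)$, $s=(s_1,\dots,s_f)$, be a formal parametrization of $Z_y$. We will deform $\lambda$ to a line through $y(s)$ on which the elements of $I$ still vanish.

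\medskip\noindent
{\bf Step 1: Constructing the deformation.}
Let $R\subset F$ be the field generated by the values $P(y)$, $P\in\PP_A$. By Lemma \ref{germ}, the rule $P(y)\mapsto P(y(s))$ defines a homomorphism $\phi\colon R\to F[[s]]$ that reduces to the inclusion at $s=0$. We can extend $\phi$ to $R(v)$ with the same property: send the elements of a transcendence basis to themselves, and then apply Hensel's lemma. Put $v(s)=\phi(v)$.

For $P\in I$, expand
\[
P\big(y(s)+\tau v(s)\big)=\sum_\gamma s^\gamma G_\gamma(\tau)
\]
by Taylor's formula at $y+\tau v$. Each $G_\gamma$ is an internal polynomial. Since $P$ vanishes identically on $\lambda$, we have $\sum_{|\beta|=j}\partial^\beta P(y)v^\beta/\beta!=0$ for each finite $j$. Applying $\phi$ to these identities shows that $G_\gamma$ vanishes to every finite order at $\tau=0$.

\medskip\noindent
{\bf Step 2: Each $G_\gamma$ is zero.}
The polynomial $G_\gamma$ lies in
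\[
V=\operatorname{span}_F\{\tau^a\,\partial^\beta P(y+\tau v)\colon a,|\beta|\leq|\gamma|\}.
\]
This space has finite dimension, and we may assume that it is nonzero. As a space of functions on $\lambda$, it depends only on $P$ and $\lambda$. It has a basis with distinct degrees $d_1<d_2<\dots<p$, and the leading coefficient of the Wronskian of this basis is a nonzero multiple of $\prod_{a<b}(d_b-d_a)\neq0$. The zero set of the Wronskian in $\lambda$ is thus a set of at most $p^{1-\eps}$ points that is definable from $P$ and $\lambda$. By \eqref{genericOnLambda}, it does not contain $y$. So no nonzero element of $V$ vanishes to order $\dim V$ at $\tau=0$, and therefore $G_\gamma=0$.

\medskip\noindent
{\bf Step 3: Counting zeros.}
By Step 2, the formal expansion of the map $(s,\tau)\mapsto y(s)+\tau v(s)$ at $(0,1)$ takes values in $Z_{x_{i-1}}$. Write $Q(y(s)+\tau v(s))=\sum s^\gamma Q_\gamma(\tau)$. Then $Q_\gamma$ has degree at most $M$, and it vanishes to order $w-|\gamma|$ at $\tau=1$. Hence $Q_\gamma=0$ whenever $|\gamma|<w-M$. Setting $\tau=0$ proves the claim.
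\end{proof}

\begin{lem}\label{chainLeaf}
Let $\mathcal F$ be an integrable distribution on $X=\loc(x|A)$ that is tangent to $(x,\ell)$. Suppose that $A$ contains the finitely many coefficients needed to define $X$ and $\mathcal F$. Then $\dim\loc(x_i|B)\leq\operatorname{rank}\mathcal F$ for every $i$.
\end{lem}
\begin{proof}
Let $F_0\subset F_A$ be the field generated by these coefficients. Let $U\subset X$ be a dense open set, defined over $F_0$, on which $X$ is smooth and $\mathcal F$ is a subbundle of $TX$. Apply Lemma \ref{SZ} over the base $A\cup\{\ell\}$. We find that $\ell\subset X$, and that the $F$-plane $\ell$ is tangent to $\mathcal F$ at every point of $\ell\cap U$. The same holds for each $\ell_j$, and $x_{j-1},x_j\in\ell_j\cap U$.

These are algebraic conditions over $F_0$. They are therefore preserved by any embedding into $\CC$ of the field generated over $F_0$ by the coordinates of $x_0,\ell_1,\dots,x_i$. Over $\CC$ the sets $\ell_j\cap U$ are connected, so the image of $x_i$ lies in the leaf of $\mathcal F$ through the image of $x_0$. Fix the embedding on $F_0(x_0)$ and let its extension vary. The images of $x_i$ then fill the complement of countably many proper subvarieties in a variety whose dimension is the transcendence degree of $x_i$ over $F_0(x_0)$. A leaf is a countable union of complex manifolds of dimension $\operatorname{rank}\mathcal F$, so this transcendence degree is at most $\operatorname{rank}\mathcal F$. Finally, $F_0(x_0)\subset F_B$.
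\end{proof}

\begin{proof}[Proof of Proposition \ref{reduction}]
Suppose that the flag is not reduced. If (i) fails, then $h<\dim X$ by \eqref{HleqDim}, and we use Lemma \ref{chainDim}. If (ii) fails, we add finitely many null elements to $A$ and use Lemma \ref{chainLeaf}. In either case $\dim\loc(x_i|B)<\dim X$ for every $i$. By Lemma \ref{chainMult}, we can replace the flag by some $(x_i,\ell_i)$ and lose at most $\theta/(2n)$ in multiplicity. The size does not increase, and the type over $A$ is unchanged. The dimension can drop at most $2n$ times, so repeating this step produces a reduced flag.
\end{proof}

\section{The Levi form argument}
In this section $(x,\ell)$ is a reduced flag over a base $A$, with size $h$ and multiplicity $\kappa$. Thus $X=\loc(x|A)$ has dimension $h$. Multiplication by $J$ is an $F$-linear map on $K^n$, and we define the distribution
\[
\DD=TX\cap J(TX).
\]
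Its fiber $\DD_x$ is the largest $K$-linear subspace of $T_xX$. Let $r=\dim_K\DD_x$. By Lemma \ref{SZ} we have $\ell\subset X$, so $\DD$ is tangent to $(x,\ell)$.

Write points of $K^n$ as $a+Jb$ with $a,b\in F^n$. After extending scalars to $F_A(J)$, we can use $z=a+Jb$ and $\bar z=a-Jb$ as independent coordinates. Then $X$ is a subvariety of $\Aff^n\times\Aff^n$, and the $F$-plane $\ell$ becomes the product $\ell\times\bar\ell$. The two factors are the eigenspaces of multiplication by $J$. Hence $\DD=\DD'\oplus\DD''$, where $\DD'$ is the kernel of $d\bar z$ on $TX$, and $\DD''$ is the kernel of $dz$. Each summand is integrable. Conjugation interchanges them, so each has rank $r$.

\subsection{The complex closure}
The next lemma is the only place where we use the polynomial Wolff axioms.

\begin{lem}\label{hull}
We have $\kappa\leq h-2r$.
\end{lem}
\begin{proof}
Let $W\subset\Aff^n$ be the Zariski closure of $z(X)$. In characteristic zero, the dimension of the image of a map is the generic rank of its differential, so $\dim W=h-r$. The variety $W$ contains $\ell$, and it is defined by finitely many elements that are null over $A$. It contains $O(q^{h-r-1})$ lines of $\LL$. By \eqref{doubleCount},
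\[
h+\kappa-2=H(\ell|A)\leq2(h-r-1).\qedhere
\]
\end{proof}

\subsection{Lines that nearly fill $\DD$}
There are $O(q^{r-1})$ lines through $x$ that are parallel to $\DD_x$, so trivially $\kappa\leq2r-2$. We now improve this bound.

\begin{prop}\label{Levi}
If $\kappa>1$, then $\kappa\leq2r-4$.
\end{prop}
\begin{proof}
Suppose that $\kappa>2r-4$. We will show that $h\leq2r+1$. Lemma \ref{hull} then gives $\kappa\leq1$.

The Levi form of $X$ is the alternating bilinear map
\[
\omega\colon\DD\times\DD\to TX/\DD,\qquad\omega(\xi,\zeta)=[\xi,\zeta]\bmod\DD.
\]
Since $\DD'$ and $\DD''$ are integrable, $\omega$ is determined by its restriction to $\DD'\times\DD''$. Let $v\in K^n$ be the direction of $\ell$. After permuting the coordinates, we can take $v_1=1$. The plane $\ell\times\bar\ell$ is an integral manifold of $\DD$ near $x$. A one-form that annihilates $\DD$ vanishes on this plane, and hence so does its exterior derivative. Therefore
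\begin{equation}\label{nullVector}
\omega_x\big((v,0),(0,\bar v)\big)=0.
\end{equation}

Let $\Gamma=\loc(v|A,x)$. This is a geometrically irreducible subvariety of the affine space $\Sigma=\{u\in\DD_x\colon u_1=1\}$, which has dimension $2r-2$ over $F$. By \eqref{HleqDim} we have $\dim\Gamma\geq\kappa>2r-4$, so $\Gamma$ has codimension at most one in $\Sigma$. After extending scalars, $\Sigma$ is a product $\Sigma'\times\Sigma''$ of affine hyperplanes in $\DD_x'$ and $\DD_x''$. Each scalar component $\beta$ of $\omega_x$ is a bilinear form on $\DD_x'\times\DD_x''$. It is determined by its restriction to $\Sigma'\times\Sigma''$, which is a polynomial of degree at most one in each factor. The coefficients of this polynomial are null over $A\cup\{x\}$, so by \eqref{nullVector} it vanishes on $\Gamma$.

\medskip\noindent
{\bf Case 1.} $\omega=0$. Then $\DD$ is integrable. Since the flag is reduced, $\DD=TX$ and $h=2r$.

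\medskip\noindent
{\bf Case 2.} $\omega\neq0$. Then $\Gamma\neq\Sigma$, so $\Gamma$ is the zero set of an absolutely irreducible polynomial $g$ that divides every $\beta$. Since $\Gamma$ is defined over $F$, it is invariant under conjugation, and so $g$ has the same degree in the two factors. Thus $g$ has bidegree $(1,1)$, and every $\beta$ is a constant multiple of $g$. Moreover, $g$ has rank at least two as a bilinear form, because it is irreducible. Consequently
\[
\DD^2=\DD+[\DD,\DD]
\]
has rank $2r+1$, and $\omega$ can be viewed as a scalar alternating form on $\DD$ of rank at least four.

Let $\xi$ be a vector field in $\DD$. Since $\omega$ has rank at least four, it does not vanish identically on the $\omega$-orthogonal complement of $\xi$. So there are $\zeta_1,\zeta_2\in\DD$ with $[\xi,\zeta_1],[\xi,\zeta_2]\in\DD$ and $[\zeta_1,\zeta_2]\notin\DD$. The field $[\zeta_1,\zeta_2]$ spans $\DD^2/\DD$, and the Jacobi identity gives
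\[
\big[\xi,[\zeta_1,\zeta_2]\big]=\big[[\xi,\zeta_1],\zeta_2\big]+\big[\zeta_1,[\xi,\zeta_2]\big]\in\DD^2.
\]
Thus $[\DD,\DD^2]\subset\DD^2$. As $\DD$ has corank one in $\DD^2$, this implies that $\DD^2$ is integrable. Since the flag is reduced, $\DD^2=TX$ and $h=2r+1$.
\end{proof}

\section{Kakeya estimates in $\FF_{p^2}^n$}
Let $(x^*,\ell^*)$ be the flag over a base $A_0$ given by Lemma \ref{firstFlag}, with size $h_0$ and multiplicity $\kappa_0$. For $\theta>0$, Proposition \ref{reduction} gives a reduced flag $(x,\ell)$ over a base $A\supset A_0$ that has the same type over $A_0$ as $(x^*,\ell^*)$. Its size and multiplicity satisfy $h\leq h_0$ and $\kappa\geq\kappa_0-\theta$. Define $\DD$ and $r$ as in the previous section.

\begin{proof}[Proof of Theorem \ref{kLinearThm}]
Take $\theta<2\eta$. The $r$-plane $x+\DD_x\subset K^n$ contains $\ell$, and it is null over $A\cup\{x\}$. Since $x$ and $x^*$ have the same type over $A_0$, we have $\log_p|\LL(x)|=\kappa_0$. If $r\leq k-1$, then transversality would give
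\[
\kappa=H(\ell|A,x)\leq\log_p\big(q^{-\eta}|\LL(x)|\big)=\kappa_0-2\eta,
\]
which is false. Hence $r\geq k$, and by Lemma \ref{hull},
\[
h_0\geq h\geq2k+\kappa_0-\theta=2k+\log_p|\LL|+2-h_0-\theta.
\]
Letting $\theta\to0$, we obtain
\[
\log_p|E|\geq h_0\geq k+1+\tfrac12\log_p|\LL|.
\]
On the other hand, a sequence of counterexamples to \eqref{kLinearBd} has $\log_p|E|\leq k+1+\frac12\log_p|\LL|-2\eps$ in the limit. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linearThm}]
Now $h_0+\kappa_0=2n$. Let $j=\lceil\kappa_0\rceil$. We claim that $j\leq(2n-4)/3$. Since $n\geq4$, we may assume that $j\geq2$. Choose $\theta$ so small that $\kappa>j-1$. The numbers $h$ and $r$ are integers, so Lemma \ref{hull} and Proposition \ref{Levi} give
\[
h\geq2r+j,\qquad2r\geq j+4.
\]
We also have $h\leq2n-\kappa_0<2n-j+1$, and thus $h\leq2n-j$. Together these inequalities give $3j+4\leq2n$, as claimed. Therefore
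\[
\log_p|E|\geq2n-\kappa_0\geq2n-\Big\lfloor\frac{2n-4}3\Big\rfloor=2d,
\]
so there is no sequence of counterexamples to \eqref{linearBd}. Finally, $\lfloor\frac{2n-4}3\rfloor=\lfloor\frac{n-1}2\rfloor$ for $n=4,5,6,7,9$, and in these dimensions the example below shows that $d$ is optimal.
\end{proof}

\appendix
\section{Are the estimates sharp?}
Let $q=p^2$, and write $\bar w=w^p$. Write $n-1=2j+i$ with $i\in\{0,1\}$. Let $\LL$ consist of the $q^{n-1}$ lines
\[
t\mapsto\Big(t,\ \big(w_s+a_st,\ b_s+\bar w_st\big)_{s=1}^j,\ \alpha+\beta t\Big),\qquad w_s\in\FF_q,\quad a_s,b_s,\alpha,\beta\in\FF_p,
\]
where the last coordinate is omitted if $i=0$. Take $Y(\ell)=\ell$. For $n=3$ this is the Heisenberg example of \cite{KLT,MT}.

We first check the axioms. The lines that are graphs over the $t$-axis are parametrized by $\FF_q^{2n-2}$. Inside this space, $\LL$ is an $\FF_p$-subspace of dimension $2n-2$ that spans over $\FF_q$. So in suitable linear coordinates, $\LL=\FF_p^{2n-2}$. Let $W$ be a variety of dimension $m$ that is cut out in degree $D$. Since a line is determined by its points at $t=0$ and $t=1$, the lines in $W$ form a variety of degree $O_{n,D}(1)$ and dimension at most $2m-2$. This variety contains $O_{n,D}(p^{2m-2})=O_{n,D}(q^{m-1})$ points of $\FF_p^{2n-2}$, as required.

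Let $(y_s,z_s)$ denote the $s$-th pair of coordinates. On each line of $\LL$ we have
\begin{equation}\label{Heis}
z_s-t\bar y_s=b_s-a_st\bar t\in\FF_p,\qquad s=1,\dots,j.
\end{equation}
Hence $|E|\leq q^{n-j/2}$, and the exponent in Conjecture \ref{mainConj} cannot be increased.

Now let $i=0$ and $k=j+1$, so that $n=2k-1$. Through each point satisfying $z_s-t\bar y_s\in\FF_p$ for all $s$, there is exactly one line of $\LL$ for each $(a_s)\in\FF_p^j$. Its direction is $(1,(a_s,\bar y_s-a_s\bar t)_{s=1}^j)$. Requiring this line to lie in a given $(k-1)$-plane confines $(a_s)$ to a proper affine subspace of $\FF_q^j$, which contains at most $p^{j-1}$ points of $\FF_p^j$. Thus $(\LL,Y)$ is $(k,\frac12)$-transverse, and
\[
|E|=q^{1+3j/2}=q^{\frac{k+1}2}|\LL|^{1/2}.
\]
So Theorem \ref{kLinearThm} is sharp for every $k$, up to the factor $q^{-\eps}$.

For Conjecture \ref{mainConj}, the loss is in the plany case. If a reduced flag has $\kappa\leq r-1$, as in the example above, then Lemma \ref{hull} gives $h-2\geq3\lceil\kappa\rceil$, and this leads to the conjectured exponent. What remains is the range $r-1<\kappa\leq2r-4$, which is nonempty once $r\geq4$.

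\end{document}
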